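\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\0}{\varnothing}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\fins}[1]{[#1]^{<\infty}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Top}{\mathbf{Top}}
\newcommand{\Err}{\mathbf{Err}}
\newcommand{\Def}{\mathbf{Def}}
\newcommand{\defeq}{\coloneqq}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
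\renewcommand{\theta}{\vartheta}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The Measurable Lov\'asz Local Lemma up to Shearer's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every locally finite Borel instance of the Lov\'asz Local Lemma satisfying the hypothesis of the General Local Lemma has a measurable solution, with respect to any probability Borel measure. This removes the error term from Bernshteyn's approximate Local Lemma, and it answers a question of Cs\'oka, Grabowski, M\'ath\'e, Pikhurko, and Tyros. More generally, an infinite form of Shearer's condition suffices, with no slack. Suppose that each bad event has probability at most $p$ and shares variables with at most $d$ others. For $d \geq 3$, measurable solutions are then guaranteed if and only if $p \leq (d-1)^{d-1}/d^d$, exactly as in the finite case; the best previous sufficient condition was $p(d+1)^8 \leq 2^{-15}$. The proof rests on two facts. First, in a random Moser--Tardos table each variable almost surely takes part in only finitely many witness structures. Second, any randomized local algorithm with an analogous finiteness property can be derandomized measurably. We also show that Baire-measurable solutions exist when $p < (d-1)^{d-1}/d^d$, while the General Local Lemma for locally finite instances fails in the sense of Baire category.
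\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hypergraph colorings in the measurable setting}

The subject of this paper is whether the Lov\'asz Local Lemma loses any strength when the functions it produces are required to be measurable. We show that for locally finite systems of constraints it loses none. We begin with a concrete consequence.

A \emph{Borel hypergraph} on a standard Borel space $X$ is a Borel family of finite subsets of $X$, called \emph{edges}. A coloring $X \to \set{0,1}$ is \emph{proper} if no edge is monochromatic. The Local Lemma was invented by Erd\H{o}s and Lov\'asz \cite{EL} in order to find such colorings, and the bounds it yields turn out to hold measurably.

\begin{theo}\label{theo:hyper}
Let $H$ be a Borel hypergraph on a standard probability space $(X,\mu)$ in which each edge meets finitely many others. Then $H$ has a $\mu$-measurable proper $2$-coloring in each of the following cases:
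\begin{enumerate}[label={\upshape(\roman*)}]
\item every edge has $k$ vertices and meets at most $d$ other edges, where $d\geq 2$ and $ed \leq 2^{k-1}$;
\item every edge $S$ has at least $3$ vertices, and $\sum 2^{-|S'|} \leq 1/8$, where $S'$ ranges over the other edges meeting $S$.
\end{enumerate}
\end{theo}

For comparison, the measurable Local Lemma of \cite{Ber23} gives (i) when $d + 1 \leq 2^{k/8-2}$. It does not apply to (ii), where the degrees may be unbounded.

\subsection{The Lov\'asz Local Lemma and its definable versions}\label{subsec:LLL}

Let $X$ be a set of \emph{variables}. An \emph{instance} of the Local Lemma (the LLL) over $X$ is a family $\B = (B_v)_{v \in V}$ of \emph{bad events}. Each $B_v$ is a Borel subset of $[0;1]^{\dom(v)}$, where the \emph{domain} $\dom(v) \subseteq X$ is finite and nonempty. We write $p_v$ for the Lebesgue measure of $B_v$. A map $f \colon X \to [0;1]$ \emph{violates} $B_v$ if $f\vert\dom(v) \in B_v$, and it is a \emph{solution} if it violates no bad event. The \emph{defect} $\Def(f)$ is the union of the domains of the violated events. Variables with other distributions, such as random colors, are obtained by composing with Borel maps defined on $[0;1]$.

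The \emph{dependency graph} of $\B$ has vertex set $V$, with distinct $u$, $v$ adjacent when $\dom(u) \cap \dom(v) \neq \0$. We write $N(v)$ for the set of neighbors of $v$ and put $N[v] \defeq N(v) \cup \set{v}$. The instance is \emph{locally finite} if every $N(v)$ is finite. It is \emph{correct} if it satisfies the hypothesis of the General LLL: for some $\omega \colon V \to [0;1)$,
\begin{equation}\label{eq:GLLL}
p_v \leq \omega(v) \prod_{u \in N(v)} (1 - \omega(u)) \qquad \text{for all } v \in V.
\end{equation}
A \emph{$(p,d)$-instance} is one with $p_v \leq p$ and $|N(v)| \leq d$ for all $v$. The Symmetric LLL says that $(p,d)$-instances have solutions when $ep(d+1) \leq 1$. Shearer \cite{She} showed that, for $d \geq 2$, the true threshold is
\[
p^\ast(d) \defeq \frac{(d-1)^{d-1}}{d^d} > \frac{1}{ed}.
\]

Now let $X$ be a standard Borel space. We call $\B$ \emph{Borel} if $V$ is a standard Borel space and both the map $v \mapsto \dom(v)$ and the set $\set{(v,w) : w \in B_v}$ are Borel. A set $X' \subseteq X$ is \emph{invariant} if each domain is contained in $X'$ or disjoint from it. Given a probability Borel measure $\mu$ on $X$, a \emph{$\mu$-measurable solution} is a Borel map $f \colon X \to [0;1]$ whose defect lies in an invariant $\mu$-null Borel set.

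Measurable versions of the LLL go back to Kun \cite{Kun} and Bernshteyn \cite{Ber19}, both of whom use the algorithm of Moser and Tardos \cite{MT}. The paper \cite{Ber19} has two main positive results. The first, the \emph{approximate LLL} \cite[Theorem 5.1]{Ber19}, gives for every correct locally finite Borel instance and every $\epsilon > 0$ a Borel map $f$ with $\mu(\Def(f)) \leq \epsilon$. The second \cite[Theorem 6.6]{Ber19} achieves $\epsilon = 0$ without local finiteness, but only for instances that are invariant under a group action factoring onto the $[0;1]$-shift. Cs\'oka, Grabowski, M\'ath\'e, Pikhurko, and Tyros \cite[\S1]{CGMPT} asked whether the Symmetric LLL holds measurably for all probability measure-preserving actions of all groups.

Progress since then has required either a restriction on the geometry of the instance or a stronger numerical hypothesis. Borel solutions exist under the usual hypothesis when the dependency graph has subexponential growth; see \cite{CGMPT} and its extension by Bernshteyn and Yu \cite{BY}. For arbitrary geometry, Bernshteyn \cite{Ber23} obtained measurable and Baire-measurable solutions when $p(d+1)^8 \leq 2^{-15}$. Bernshteyn and Weilacher \cite{BW} lowered the requirement to $p(d+1)^2 \leq e^{-2}$ for Baire-measurable solutions, and for measurable solutions in the hyperfinite case. One cannot ask for Borel solutions in general: Thornton \cite{Tho} showed that they may fail to exist even when $p = 2^{-d}$.

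\subsection{Overview of the main results and the structure of the paper}

\subsubsection*{The measurable LLL}

For a finite set $\Lambda \subseteq V$, let
\[
Z_\Lambda \defeq \sum_{I} (-1)^{|I|} \prod_{v \in I} p_v,
\]
where $I$ ranges over the subsets of $\Lambda$ that are independent in the dependency graph. Shearer's condition for a finite instance is that all these numbers be positive. We use the following infinite form of it.

\begin{defn}[\textbf{Shearer-correct instances}]\label{defn:Shearer}
A locally finite instance is \emph{Shearer-correct} if $Z_\Lambda > 0$ for all finite $\Lambda \subseteq V$ and, for each $v \in V$,
\begin{equation}\label{eq:ratio}
\inf_{\Lambda \text{ finite}} \frac{Z_\Lambda}{Z_{\Lambda \setminus \set{v}}} > 0.
\end{equation}
\end{defn}

The infimum in \eqref{eq:ratio} need not be bounded away from zero uniformly in $v$.

\begin{theo}[\textbf{Measurable LLL}]\label{theo:main}
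Let $\B$ be a locally finite Borel instance over a standard probability space $(X,\mu)$. If $\B$ is Shearer-correct, and in particular if $\B$ is correct, then $\B$ has a $\mu$-measurable solution.
\end{theo}

Thus the approximate LLL of \cite{Ber19} holds with $\epsilon = 0$; see Remark~\ref{remk:frameworks} for a comparison of the two formalisms. We assume no group action, no invariance of $\mu$, and no uniform bound on the degrees or on the sizes of the domains. In the symmetric case, Theorem~\ref{theo:main} gives the exact range of parameters and answers the question from \cite{CGMPT} affirmatively.

\begin{theo}[\textbf{The symmetric case}]\label{theo:sym}
Let $d \geq 2$ and $0 < p < 1$. The following are equivalent:
\begin{enumerate}[label={\upshape(\roman*)}]
\item every Borel $(p,d)$-instance over a standard probability space $(X,\mu)$ has a $\mu$-measurable solution;
\item either $d \geq 3$ and $p \leq p^\ast(d)$, or $d = 2$ and $p < p^\ast(2) = 1/4$.
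\end{enumerate}
\end{theo}

The example for $d = 2$ and $p = 1/4$ shows that \eqref{eq:ratio} cannot be omitted from Theorem~\ref{theo:main}. Local finiteness cannot be omitted either, by \cite[Theorem 7.1]{Ber19}. In particular, our result does not replace \cite[Theorem 6.6]{Ber19} for instances that are not locally finite.

\subsubsection*{Moser--Tardos theory}

Moser and Tardos explain each resampling by a finite witness structure, which we call a pyramid. It is known that in a random table each bad event is the top of only finitely many pyramids. In Section~\ref{sec:MT} we prove that each bad event also \emph{occurs in} only finitely many pyramids. Roughly speaking, a resampling has finitely many consequences as well as finitely many causes.

\subsubsection*{Stable algorithms}

Section~\ref{sec:stable} is independent of the LLL. Suppose that a locally checkable problem is solved by a convergent sequence of randomized local rules, and that changing the random input at one vertex almost surely affects only finitely many outputs. We show that the problem then has a measurable solution for every probability Borel measure (Theorem~\ref{theo:transfer}). Section~\ref{sec:proof} combines the two ingredients, and Section~\ref{sec:sharp} proves sharpness.

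\subsubsection*{Baire category}

In Section~\ref{sec:Baire} we use a different method to locate the threshold for Baire-measurable solutions. We also show that Theorem~\ref{theo:main} has no full analog for category.

\begin{theo}[\textbf{Baire-measurable LLL}]\label{theo:Baire}
\mbox{}
\begin{enumerate}[label={\upshape(\roman*)}]
\item Let $\B$ be a Borel $(p,d)$-instance over a Polish space $X$, where $d \geq 2$ and $p < p^\ast(d)$. Then there is a Borel map $f \colon X \to [0;1]$ whose defect lies in an invariant meager set.
\item There is a correct locally finite Borel instance over a Polish space such that $\Def(f)$ is nonmeager for every Baire-measurable map $f$.
\end{enumerate}
\end{theo}

We do not know whether (i) remains true for $p = p^\ast(d)$ when $d \geq 3$.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Kec} for descriptive set theory. The set $\fins{X}$ of finite subsets of a standard Borel space is standard Borel, as is the set of finite partial functions between two standard Borel spaces. By the Luzin--Novikov theorem \cite[Theorem 18.10]{Kec}, Borel sets with countable sections can be enumerated by Borel partial functions, and quantification over such sections preserves Borelness. We use this freely.

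In a graph, $N_r[w]$ is the ball of radius $r$ around $w$, so $N_1[w] = N[w]$. A set of vertices is \emph{$r$-separated} if its distinct elements are at distance greater than $r$. Locally finite Borel graphs have countable Borel proper colorings \cite{KST}. Applying this to powers of a graph gives:

\begin{lemma}\label{lemma:sep}
For every $r \in \N$, the vertex set of a locally finite Borel graph can be partitioned into countably many $r$-separated Borel sets.
\end{lemma}

Next we recall some standard facts about the numbers $Z_\Lambda$; see \cite{She, SS}. Fix a locally finite graph on $V$ and nonnegative weights $\mathbf{p} = (p_v)_{v \in V}$. We write $Z_\Lambda(\mathbf p)$ when the weights need to be specified, and $\Lambda - v$ for $\Lambda \setminus \set{v}$. Call $\mathbf p$ \emph{admissible on} $\Lambda$ if $Z_{\Lambda'} > 0$ for all finite $\Lambda' \subseteq \Lambda$. For finite $\Lambda$ and $v \in \Lambda$,
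\begin{equation}\label{eq:Z}
Z_\Lambda = Z_{\Lambda - v} - p_v Z_{\Lambda \setminus N[v]}.
\end{equation}
When $\mathbf p$ is admissible on $\Lambda - v$, set $\varrho_{\mathbf p}(v,\Lambda) \defeq 1 - Z_\Lambda/Z_{\Lambda - v}$. List the neighbors of $v$ in $\Lambda$ as $u_1, \ldots, u_m$, following a fixed linear order on $V$, and let $\Lambda_i \defeq \Lambda \setminus \set{v, u_1, \ldots, u_{i-1}}$. Then \eqref{eq:Z} telescopes to
\begin{equation}\label{eq:rec}
\varrho_{\mathbf p}(v,\Lambda) = p_v \prod_{i=1}^m \big(1 - \varrho_{\mathbf p}(u_i, \Lambda_i)\big)^{-1}.
\end{equation}

\begin{lemma}\label{lemma:criteria}
The weights $\mathbf p$ are admissible on $V$ and satisfy \eqref{eq:ratio} in each of the following cases:
\begin{enumerate}[label={\upshape(\alph*)}]
\item \eqref{eq:GLLL} holds for some $\omega \colon V \to [0;1)$;
\item $p_v \leq p$ and $|N(v)| \leq d$ for all $v$, where $p$ and $d$ are as in Theorem~\ref{theo:sym}{\upshape(ii)}.
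\end{enumerate}
\end{lemma}
\begin{proof}
We use \eqref{eq:rec} and induction on $|\Lambda|$. In case (a), we get $Z_\Lambda > 0$ and $\varrho_{\mathbf p}(v,\Lambda) \leq \omega(v) < 1$.

In case (b), note that $u_i$ has at most $d-1$ neighbors in $\Lambda_i$ and that $p(1-1/d)^{-(d-1)} \leq 1/d$. Hence $\varrho_{\mathbf p}(v,\Lambda) \leq 1/d$ whenever $v$ has at most $d-1$ neighbors in $\Lambda$, and $\varrho_{\mathbf p}(v,\Lambda) \leq p(1-1/d)^{-d}$ always. The last number is at most $1/(d-1) < 1$ if $d \geq 3$, and it equals $4p < 1$ if $d = 2$.
\end{proof}

\section{Moser--Tardos theory}\label{sec:MT}

Throughout this section, $\B$ is a locally finite instance over a set $X$. The material in \S\S\ref{subsec:heaps} and \ref{subsec:gen} is known, and we include the short proofs. Heaps are due to Cartier and Foata \cite{CF} and Viennot \cite{Vie}. They entered the analysis of the Moser--Tardos algorithm in the work of Kolipaka and Szegedy \cite{KS}, and they are essentially the witness DAGs of \cite{HH} and the neat piles of \cite{Ber19}.

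\subsection{Heaps and tables}\label{subsec:heaps}

Consider finite words over the alphabet $V$, and allow two consecutive letters to be transposed if their domains are disjoint. A \emph{heap} is an equivalence class of words under these moves. Heaps form a monoid under concatenation.

The occurrences of letters in a heap $H$ are its \emph{pieces}, and the letter of a piece is its \emph{label}. The pieces are partially ordered by the transitive closure of the relation ``$a$ precedes $b$, and their labels are equal or adjacent.'' Thus pieces with equal or adjacent labels are comparable, and if $b$ covers $a$, then their labels are equal or adjacent. The factorizations $H = H'H''$ correspond bijectively to the down-sets of $H$: the factor $H'$ is the down-set and $H''$ is its complement, both with the induced order.

Let $\Top(H)$ be the set of labels of the maximal pieces of $H$. A \emph{pyramid with top $v$} is a heap with a unique maximal piece, labeled $v$. For a piece $a$ of $H$, the pieces $b \leq a$ form a pyramid $H_{\leq a}$. The \emph{weight} $p^H$ is the product of $p_v$ over the labels of all pieces, with multiplicity. By local finiteness, there are only finitely many pyramids with a given top and a given number of pieces.

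A \emph{table} is a map $\theta \colon X \times \N \to [0;1]$. If $a$ is a piece with label $v$ and $x \in \dom(v)$, let $\tau_a(x)$ be the number of pieces $b < a$ such that the domain of the label of $b$ contains $x$. A heap $H$ \emph{appears} in $\theta$ if
\begin{equation}\label{eq:appear}
\big(\theta(x, \tau_a(x))\big)_{x \in \dom(v)} \in B_v \qquad \text{for every piece $a$ of $H$, where $v$ is the label of $a$.}
\end{equation}
The condition on $a$ depends only on $H_{\leq a}$. Let $t_H(x)$ be the number of pieces of $H$ such that the domain of the label contains $x$, and define the \emph{shifted table} $\theta^H(x,i) \defeq \theta(x, i + t_H(x))$. Then
\begin{equation}\label{eq:shift}
HH' \text{ appears in } \theta \quad\Longleftrightarrow\quad H \text{ appears in } \theta \text{ and } H' \text{ appears in } \theta^H.
\end{equation}

A \emph{random table} has independent uniform entries. Each probabilistic statement below concerns finitely many components of the dependency graph, and so involves only countably many entries. Distinct pieces of $H$ inspect disjoint sets of entries, and none of those entries is used in $\theta^H$. Hence, for a random table $\theta$ and a measurable set $C$ of tables,
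\begin{equation}\label{eq:indep}
\PP[H \text{ appears in } \theta \text{ and } \theta^H \in C] = p^H \cdot \PP[\theta \in C].
\end{equation}

\subsection{Generating functions}\label{subsec:gen}

For $\Lambda \subseteq V$ and $S \in \fins{V}$, let $\sigma_\Lambda(S) \in [1;\infty]$ be the total weight of the heaps $H$ with all labels in $\Lambda$ and with $\Top(H) \subseteq S$. The empty heap is included, so $\sigma_\Lambda(\0) = 1$. Put $\sigma \defeq \sigma_V$, and write $S + u$ for $S \cup \set{u}$. We have
\begin{align}
\sigma_\Lambda(S + u) &= \sigma_\Lambda(S) + \mathbf{1}_\Lambda(u)\, p_u\, \sigma_\Lambda(S \cup N[u]) && \text{for } u \notin S, \label{eq:sigma1}\\
\sigma_\Lambda(S \cup T) &= \sigma_\Lambda(S)\, \sigma_{\Lambda \setminus S}(T) && \text{for all } S, T \in \fins{V}. \label{eq:sigma2}
\end{align}
For \eqref{eq:sigma1}, note that the heaps with $u \in \Top(H) \subseteq S + u$ are exactly the products $H'u$ with $\Top(H') \subseteq S \cup N[u]$. For \eqref{eq:sigma2}, factor off the down-set generated by the pieces with labels in $S$.

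\begin{lemma}[\textbf{Minimality}]\label{lemma:min}
Let $\Lambda \subseteq V$. Suppose that $\phi \colon \fins{V} \to [0;\infty)$ satisfies $\phi(\0) = 1$ and
\[
\phi(S + u) \geq \phi(S) + \mathbf{1}_\Lambda(u)\, p_u\, \phi(S \cup N[u]) \qquad \text{whenever } u \notin S.
\]
Then $\sigma_\Lambda \leq \phi$.
\end{lemma}
\begin{proof}
Let $\sigma^k(S)$ be the contribution to $\sigma_\Lambda(S)$ of the heaps with fewer than $k$ pieces. Then $\sigma^0 = 0$ and $\sigma^{k+1}(\0) = 1$. The proof of \eqref{eq:sigma1} gives $\sigma^{k+1}(S+u) = \sigma^{k+1}(S) + \mathbf{1}_\Lambda(u) p_u \sigma^k(S \cup N[u])$. So $\sigma^k(S) \leq \phi(S)$, by induction on $k$ and, for fixed $k$, on $|S|$.
\end{proof}

\begin{lemma}\label{lemma:inversion}
If $\Lambda$ is finite and $\mathbf p$ is admissible on $\Lambda$, then $\sigma_\Lambda(S) = Z_{\Lambda \setminus S}/Z_\Lambda$ for all $S \in \fins{V}$. Consequently, if $\B$ is Shearer-correct, then $\sigma(S) < \infty$ for all $S \in \fins{V}$.
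\end{lemma}
\begin{proof}
By \eqref{eq:Z}, the function $S \mapsto Z_{\Lambda\setminus S}/Z_\Lambda$ satisfies the hypothesis of Lemma~\ref{lemma:min}, so $\sigma_\Lambda$ is finite. Now use induction on $|\Lambda|$. For $u \in \Lambda$, the identities \eqref{eq:sigma1} and \eqref{eq:sigma2} give
\[
\sigma_\Lambda(\set{u}) = 1 + p_u\, \sigma_\Lambda(\set{u})\, \sigma_{\Lambda - u}(N[u]).
\]
Hence $1/\sigma_\Lambda(\set{u}) = 1 - p_u Z_{\Lambda \setminus N[u]}/Z_{\Lambda - u} = Z_\Lambda/Z_{\Lambda - u}$. If $u \in S \cap \Lambda$, the formula follows from $\sigma_\Lambda(S) = \sigma_\Lambda(\set{u})\sigma_{\Lambda - u}(S)$. If $S \cap \Lambda = \0$, both sides equal $1$.

Finally, $\sigma(\set{v})$ is the supremum of $\sigma_\Lambda(\set{v})$ over finite $\Lambda$, so it is finite by \eqref{eq:ratio}. By \eqref{eq:sigma2}, $\sigma(S) \leq \prod_{v \in S}\sigma(\set{v})$.
\end{proof}

\subsection{Each event occurs in finitely many pyramids}

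Assume from now on that $\B$ is Shearer-correct. The expected number of pyramids with top $v$ that appear in a random table is $\sigma(\set{v}) - 1 < \infty$. We have no such first moment bound for the pyramids that merely contain $v$. Instead we use an induction in the style of Shearer's, with \eqref{eq:indep} as the source of independence. Shifting a table in this way is familiar from Wilson's cycle popping \cite{Wil}.

\begin{prop}[\textbf{Escape probability}]\label{prop:escape}
Fix $\Lambda \subseteq V$. For $S \in \fins{V}$, let $C(S)$ be the set of tables in which there appears a heap with pieces $a \leq b$ such that the label of $a$ is in $S$ and the label of $b$ is not in $\Lambda$. Then, for a random table $\theta$,
\[
\PP[\theta \in C(S)] \leq 1 - \frac{\sigma_\Lambda(S)}{\sigma(S)}.
\]
\end{prop}
\begin{proof}
In the definition of $C(S)$ we may replace the heap by the pyramid below $b$, so $C(S)$ is a countable union of measurable sets. Put $\pi(S) \defeq \PP[\theta \notin C(S)]$. We show that $\phi \defeq \sigma\pi$ satisfies the hypothesis of Lemma~\ref{lemma:min}, which gives the result. Clearly $\phi(\0) = 1$.

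Fix $S$ and $u \notin S$. Let $\mathscr P$ be the set of pyramids with top $u$ in which no piece other than the maximal one has its label in $S + u$. Their total weight is $q \defeq p_u \sigma_{V \setminus (S+u)}(N[u])$. By \eqref{eq:sigma2} and \eqref{eq:sigma1},
\begin{equation}\label{eq:q}
q\, \sigma(S+u) = p_u\, \sigma(S \cup N[u]) \qquad \text{and} \qquad (1-q)\, \sigma(S+u) = \sigma(S).
\end{equation}

Suppose that $\theta \in C(S+u) \setminus C(S)$, and let $H$, $a$, $b$ witness that $\theta \in C(S+u)$. Then $a$ is labeled $u$, and we may take it to be the lowest piece with this label. No piece below $a$ has its label in $S$, since $\theta \notin C(S)$. So $P \defeq H_{\leq a}$ belongs to $\mathscr P$. Write $H = PH'$. By \eqref{eq:shift}, $P$ appears in $\theta$ and $H'$ appears in $\theta^P$. We make two observations.
\begin{itemize}
\item[--] We have $\theta^P \notin C(S)$. Indeed, if a heap $H''$ witnessed $\theta^P \in C(S)$, then $PH''$ would witness $\theta \in C(S)$.
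\item[--] If $u \in \Lambda$, then $\theta^P \in C(S \cup N[u])$. Indeed, in this case $a < b$, so some piece $a' \leq b$ covers $a$. The label of $a'$ is in $N[u]$, and both $a'$ and $b$ lie in $H'$.
\end{itemize}
Note that $C(S) \subseteq C(S \cup N[u])$. Summing \eqref{eq:indep} over $P \in \mathscr P$, we obtain
\[
\pi(S) - \pi(S+u) \leq q\big(\pi(S) - \mathbf{1}_\Lambda(u)\,\pi(S \cup N[u])\big).
\]
That is, $\pi(S+u) \geq (1-q)\pi(S) + \mathbf{1}_\Lambda(u)\, q\, \pi(S \cup N[u])$. Multiplying by $\sigma(S+u)$ and using \eqref{eq:q} yields the inequality required in Lemma~\ref{lemma:min}.
\end{proof}

\begin{corl}\label{corl:finite}
Let $\B$ be Shearer-correct and let $v \in V$. Almost surely, only finitely many pyramids that appear in a random table have a piece labeled $v$.
\end{corl}
\begin{proof}
Apply Proposition~\ref{prop:escape} with $S = \set{v}$ and $\Lambda = N_k[v]$. As $k \to \infty$, $\sigma_\Lambda(S)$ increases to $\sigma(S) < \infty$. So almost surely there is $k$ such that every appearing pyramid with a piece labeled $v$ has its top in $N_k[v]$. For each $k$, the number of appearing pyramids with top in $N_k[v]$ has finite expectation.
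\end{proof}

\section{From stable algorithms to measurable solutions}\label{sec:stable}

\subsection{Definitions and the statement of the theorem}

Fix a locally finite Borel graph on a standard Borel space $W$. A \emph{local problem} with values in a standard Borel space $Y$ is a Borel set $\Pi$ of pairs $(w,\psi)$, where $w \in W$ and $\psi \colon N[w] \to Y$. The set of \emph{errors} of a map $h \colon W \to Y$ is
\[
\Err(h) \defeq \set{w \in W : (w, h\vert N[w]) \notin \Pi}.
\]
An \emph{operator of radius $r$} is a map $F \colon Y_1^W \to Y_2^W$, where $Y_1$ and $Y_2$ are standard Borel spaces, such that $F(h)(w)$ is a Borel function of the pair $(w, h\vert N_r[w])$. An \emph{operator} is an operator of some finite radius. Operators send Borel maps to Borel maps, and they are closed under composition.

Fix a standard probability space $(\Omega,\nu)$. A \emph{random input} is a map $\theta \colon W \to \Omega$ whose values are independent with law $\nu$. As before, a statement about a given vertex involves only its countable component.

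\begin{defn}[\textbf{Stable algorithms}]
A \emph{stable algorithm} for $\Pi$ is a sequence of operators $F_n \colon \Omega^W \to Y^W$, with $F_n$ of radius $n$, such that the following hold for each $w \in W$ and a random input $\theta$:
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item\label{S1} almost surely, the sequence $F_n(\theta)(w)$ is eventually constant, and $w \notin \Err(F_n(\theta))$ for all large $n$;
\item\label{S2} if $\theta^\ast$ is obtained from $\theta$ by independently resampling the value at $w$, then almost surely there is a finite set outside of which $F_n(\theta)$ and $F_n(\theta^\ast)$ agree for all $n$.
\end{enumerate}
\end{defn}

\begin{theo}[\textbf{Measurable derandomization}]\label{theo:transfer}
If $\Pi$ has a stable algorithm, then for every probability Borel measure $\mu$ on $W$ there is a Borel map $h \colon W \to Y$ such that the union of the components meeting $\Err(h)$ is $\mu$-null.
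\end{theo}

By the Feldman--Moore theorem, the components are the orbits of a countable group $\set{g_0, g_1, \ldots}$ of Borel automorphisms. After replacing $\mu$ by $\sum_i 2^{-i-1} (g_i)_\ast\mu$, it suffices to achieve $\mu(\Err(h)) = 0$.

\subsection{Outline of the proof}

As in \cite[\S5]{Ber19} and \cite{CGMPT}, one can imitate a random input within any bounded distance by assigning random values to the parts of a partition from Lemma~\ref{lemma:sep}. This gives Borel maps $g_0$, $g_1$, \ldots{} with fewer and fewer errors, but they have no reason to converge.

We will construct operators $\Phi_j$ that never create errors and that carry $g_{j+1}$ almost to $g_j$. The maps $\Phi_0 \circ \cdots \circ \Phi_{j-1}(g_j)$ will then converge, provided that ``almost'' at stage $j$ is small enough relative to the radii of $\Phi_0$, \ldots, $\Phi_{j-1}$. For this to be possible, the radius of $\Phi_j$ has to be fixed \emph{before} we decide how accurate $g_j$ and $g_{j+1}$ are.

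To build $\Phi_j$, we gradually exchange the input of $g_{j+1}$ with the input of $g_j$, refusing any exchange that has a long-range effect. The rule for refusing is symmetric in the two values, as in the Metropolis algorithm. Hence the distribution of the input never changes, and refusals remain rare throughout.

\subsection{The morphing lemma}

For a random set $D \subseteq W$ and $L \in \N$, define
\[
\|D\|_L \defeq \int_W \PP\big[D \cap N_L[w] \neq \0\big] \, \mathrm{d}\mu(w).
\]
We only use this when the indicator of $D$ is obtained from random inputs by an operator, so the integrand is Borel. The quantity $\|D\|_L$ is subadditive in $D$. We write $\set{h \neq h'}$ for the set where two maps differ. Balls are finite, so \ref{S1} and dominated convergence give, for every $L$,
\begin{equation}\label{eq:conv}
\lim_{m \to \infty} \sup_{n \geq m} \big\|\set{F_m(\theta) \neq F_n(\theta)}\big\|_L = 0 \qquad\text{and}\qquad \lim_{n\to\infty} \big\|\Err(F_n(\theta))\big\|_L = 0.
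\end{equation}
For $z \in W$, let $\theta^\ast$ be $\theta$ with the value at $z$ resampled, and set
\[
\gamma_r(z) \defeq \sup_n \PP\big[F_n(\theta) \text{ and } F_n(\theta^\ast) \text{ differ somewhere outside } N_r[z]\big].
\]
Each $\gamma_r$ is Borel, and $\gamma_r \to 0$ pointwise by \ref{S2}.

\begin{lemma}[\textbf{Morphing}]\label{lemma:morph}
For all $L \in \N$ and $\epsilon > 0$ there exist $L' \in \N$ and $n^\ast \in \N$ with the following property. For every $n \geq n^\ast$ there is an operator $M \colon \Omega^W \times \Omega^W \times Y^W \to Y^W$ such that:
\begin{enumerate}[label={\upshape(M\arabic*)}]
\item\label{M1} $M(\theta',\theta,h)(w)$ depends on $h$ only through $h\vert N_{L'}[w]$;
\item\label{M2} $\Err(M(\theta',\theta,h)) \subseteq \Err(h)$ for all $\theta'$, $\theta$, $h$;
\item\label{M3} if $\theta'$ and $\theta$ are independent random inputs, then $\big\|\set{M(\theta',\theta,F_n(\theta')) \neq F_n(\theta)}\big\|_L \leq \epsilon$.
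\end{enumerate}
\end{lemma}

The radius of $M$ in its first two arguments may depend on $n$, but $L'$ does not.

\begin{proof}
\textsc{Step 1: Parameters.} Let $\delta \defeq \epsilon/6$. By \eqref{eq:conv}, choose $m$ so that
\begin{equation}\label{eq:m}
\big\|\set{F_m(\theta) \neq F_n(\theta)}\big\|_L \leq \delta \qquad \text{for all } n \geq m.
\end{equation}
Put $K \defeq L + m$. By dominated convergence, choose $r$ so that
\begin{equation}\label{eq:r}
\int_W \min\Big\{1, \sum_{z \in N_K[w]} \gamma_r(z)\Big\}\, \mathrm{d}\mu(w) \leq \delta.
\end{equation}
By Lemma~\ref{lemma:sep}, choose disjoint $(2r+2)$-separated Borel sets $A_1$, \ldots, $A_T$ with $\|W \setminus \bigcup_t A_t\|_K \leq \delta$. Set $L' \defeq T(2r+2)$. By \eqref{eq:conv}, choose $n^\ast \geq m$ so that
\begin{equation}\label{eq:n}
T \cdot \big\|\Err(F_n(\theta))\big\|_{L+L'} \leq \delta \qquad \text{for all } n \geq n^\ast.
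\end{equation}
Now fix $n \geq n^\ast$, and choose disjoint $2n$-separated Borel sets $A'_1$, \ldots, $A'_{T'}$ with $\|W \setminus \bigcup_s A'_s\|_K \leq \delta$.

\smallskip
\textsc{Step 2: Exchanging the inputs.} We maintain a pair $(\alpha,\beta)$ of maps $W \to \Omega$, initially equal to $(\theta',\theta)$. Process the sets $A_t \cap A'_s$ in the lexicographic order of $(t,s)$, as follows. Let $A$ be the current set. For $z \in A$, let $\alpha^z$ be $\alpha$ with the value at $z$ replaced by $\beta(z)$. Call $z$ \emph{safe} if $F_n(\alpha)$ and $F_n(\alpha^z)$ agree outside $N_r[z]$. Exchange $\alpha(z)$ with $\beta(z)$ at all safe $z \in A$ simultaneously.

Whether $z$ is safe depends only on $\beta(z)$ and $\alpha \vert N_{2n}[z]$, so each step is an operator. Moreover, every ball of radius $n$ contains at most one point of $A$. Therefore the step changes $F_n(\alpha)$ only inside $\bigcup_{z \in A} N_r[z]$. Let $\alpha_0 \defeq \theta'$, let $\alpha_t$ be the value of $\alpha$ once all the sets $A_t \cap A'_s$ with $s \leq T'$ have been processed, and put $h_t \defeq F_n(\alpha_t)$. We have shown that
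\begin{equation}\label{eq:local}
h_t = h_{t-1} \quad \text{outside} \quad \bigcup_{z \in A_t} N_r[z].
\end{equation}

Suppose now that $\theta'$ and $\theta$ are independent random inputs. We claim that $\alpha$ and $\beta$ are independent random inputs after every step. To see this, condition on the values of $\alpha$ and $\beta$ outside $A$. Since $A$ is $2n$-separated, the safety of $z \in A$ then depends only on the pair $(\alpha(z),\beta(z))$, and it is unchanged when the two entries are exchanged. So the step acts separately on these independent pairs, by reflecting a symmetric subset of $\Omega^2$ and fixing its complement. Such a map preserves $\nu \times \nu$, which proves the claim.

It follows that each $\alpha_t$ is a random input, and that a vertex $z$ is unsafe with probability at most $\gamma_r(z)$ when it is processed. No vertex is processed twice, so $\alpha_T(z) = \theta(z)$ whenever $z$ is processed and found safe. By \eqref{eq:r} and the choice of the sets $A_t$ and $A'_s$, we get $\|\set{\alpha_T \neq \theta}\|_K \leq 3\delta$. Since $F_m$ has radius $m$, this gives $\|\set{F_m(\alpha_T) \neq F_m(\theta)}\|_L \leq 3\delta$. Applying \eqref{eq:m} to both $\alpha_T$ and $\theta$, we conclude that
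\begin{equation}\label{eq:end}
\big\|\set{h_T \neq F_n(\theta)}\big\|_L \leq 5\delta.
\end{equation}

\smallskip
\textsc{Step 3: The operator $M$.} Given $\theta'$, $\theta$, and $h$, compute $h_0$, \ldots, $h_T$ as in Step 2. Define maps $k_0$, \ldots, $k_T$, starting with $k_0 \defeq h$. For $z \in A_t$, the \emph{trial map} at $z$ is the map equal to $h_t$ on $N_r[z]$ and to $k_{t-1}$ elsewhere. We \emph{accept} $z$ if its trial map has no errors in $N_{r+1}[z]$. Let $k_t$ equal $h_t$ on $N_r[z]$ for all accepted $z \in A_t$, and equal $k_{t-1}$ everywhere else. Set $M(\theta',\theta,h) \defeq k_T$.

The value $k_t(u)$ depends on $k_{t-1}$ only through $k_{t-1}\vert N_{2r+2}[u]$, which gives \ref{M1}. Since $A_t$ is $(2r+2)$-separated, each set $N[u]$ meets at most one ball $N_r[z]$ with $z \in A_t$. So $k_t$ agrees on $N[u]$ either with $k_{t-1}$ or with a trial map that has no error at $u$. This gives \ref{M2}.

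For \ref{M3}, take $h = h_0 = F_n(\theta')$. We show by induction on $t$ that $k_t(u) = h_t(u)$ whenever none of $h_1$, \ldots, $h_t$ has an error in $N_{t(2r+2)}[u]$. For such $u$ and $t \geq 1$, the induction hypothesis gives $k_{t-1} = h_{t-1}$ on $N_{2r+2}[u]$. If $u$ lies in no ball $N_r[z]$ with $z \in A_t$, we are done by \eqref{eq:local}. Suppose that $u \in N_r[z]$. Then $N_{r+2}[z]$ is contained in $N_{2r+2}[u]$ and meets no other such ball. By \eqref{eq:local}, the trial map at $z$ agrees with $h_t$ on $N_{r+2}[z]$. Hence $z$ is accepted, and $k_t(u) = h_t(u)$.

Each $\alpha_t$ is a random input, so \eqref{eq:n} now yields $\|\set{k_T \neq h_T}\|_L \leq \delta$. Together with \eqref{eq:end}, this proves \ref{M3}.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{theo:transfer}}

Set $L_0 \defeq 1$. Given $L_j$, apply Lemma~\ref{lemma:morph} with $L = L_j$ and $\epsilon = 2^{-j}$ to obtain $L'_j$ and $n^\ast_j$. Put $L_{j+1} \defeq L_j + L'_j$. By \eqref{eq:conv}, choose $n_j \geq n_j^\ast$, larger than all previously chosen $n_i$, so that
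\begin{equation}\label{eq:nj}
\sup_{n \geq n_j} \big\|\set{F_{n_j}(\theta) \neq F_n(\theta)}\big\|_{L_{j+1}} \leq 2^{-j} \qquad\text{and}\qquad \big\|\Err(F_{n_j}(\theta))\big\|_0 \leq 2^{-j}.
\end{equation}
Let $M_j$ be the operator given by the lemma for $n = n_j$.

For any sequence of maps $\theta_0$, $\theta_1$, \ldots{} from $W$ to $\Omega$, define
\[
g_j \defeq F_{n_j}(\theta_j) \qquad\text{and}\qquad \Phi_j(h) \defeq M_j(\theta_{j+1},\theta_j,h).
\]
Say that $w$ is \emph{$j$-bad} if $w \in \Err(g_j)$ or if $\Phi_j(g_{j+1})$ and $g_j$ differ somewhere in $N_{L_j}[w]$.

Suppose first that the $\theta_j$ are independent random inputs. If $g_{j+1}$ agrees with $F_{n_j}(\theta_{j+1})$ on $N_{L_{j+1}}[w]$, then by \ref{M1} their images under $\Phi_j$ agree on $N_{L_j}[w]$. So \eqref{eq:nj} and \ref{M3} give
\begin{equation}\label{eq:bad}
\int_W \PP[w \text{ is $j$-bad}] \,\mathrm{d}\mu(w) \leq 3 \cdot 2^{-j}.
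\end{equation}

There are integers $R_0 \leq R_1 \leq \cdots$ such that whether $w$ is $j$-bad is a Borel function of $w$ and the restrictions of $\theta_j$ and $\theta_{j+1}$ to $N_{R_j}[w]$. By Lemma~\ref{lemma:sep}, there are Borel maps $c_j \colon W \to \N$ with $c_j$ injective on every ball of radius $R_j$. Let $\xi = (\xi_{j,i})_{j,i \in \N}$ be independent with law $\nu$, and now take
\[
\theta_j(w) \defeq \xi_{j,c_j(w)}.
\]
On each ball of radius $R_j$, the pair $(\theta_j,\theta_{j+1})$ has the same distribution as before, so \eqref{eq:bad} still holds. By Fubini's theorem and the Borel--Cantelli lemma, we can fix $\xi$ so that $\mu$-almost every $w$ is $j$-bad for only finitely many $j$. For this $\xi$, all the maps $\theta_j$ are Borel.

Define Borel maps $h^{(j)} \defeq \Phi_0 \circ \cdots \circ \Phi_{j-1}(g_j)$. By \ref{M2}, $\Err(h^{(j)}) \subseteq \Err(g_j)$. By \ref{M1}, the restriction of $\Phi_0 \circ \cdots \circ \Phi_{j-1}(h)$ to $N[w]$ depends only on $h \vert N_{L_j}[w]$. Consequently, if $w$ is not $j$-bad, then $w \notin \Err(h^{(j)})$ and $h^{(j+1)}$ agrees with $h^{(j)}$ on $N[w]$.

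Let $h(u)$ be the eventual value of $h^{(j)}(u)$ where this exists, and a fixed element of $Y$ elsewhere. Then $h$ is Borel and $\mu(\Err(h)) = 0$. \qed

\section{Proof of the measurable LLL}\label{sec:proof}

Let $\B$ be a Shearer-correct locally finite Borel instance over $(X,\mu)$. By Lemma~\ref{lemma:criteria}, this covers the case of correct instances.

We do not apply Theorem~\ref{theo:transfer} to the output of the Moser--Tardos algorithm. That output depends on how conflicts between overlapping violated events are resolved, and Corollary~\ref{corl:finite} does not control this dependence. We apply it to the problem of producing a table together with a certificate that the algorithm terminates locally.

\subsection{Certified tables}

Let $W \defeq X \sqcup V$. Join $u$, $v \in V$ if they are adjacent in the dependency graph, and join $x \in X$ to $v \in V$ if $x \in \dom(v)$. This is a locally finite Borel graph, and we regard $\mu$ as a measure on $W$. In this section, $N[v]$ continues to refer to the dependency graph.

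The heaps form a standard Borel space, being the quotient of the space of words by a Borel equivalence relation with finite classes. Let $Y$ be the disjoint union of $[0;1]^\N$ and the space of finite sets of heaps. Our local problem $\Pi$ requires $h(x) \in [0;1]^\N$ at each $x \in X$. At each $v \in V$, it requires that $h(x) \in [0;1]^\N$ for all $x \in \dom(v)$, that $h(u)$ be a finite set of heaps for all $u \in N[v]$, and that the following closure condition hold.
\begin{itemize}
\item[$(\ast)$] Let $P$ be a pyramid with top $v$ and maximal piece $a$. Suppose that $\big(h(x)(\tau_a(x))\big)_{x \in \dom(v)} \in B_v$, and that $P_{\leq b} \in h(u)$ for every piece $b \neq a$ with label $u \in N[v]$. Then $P \in h(v)$.
\end{itemize}
There are countably many pyramids with a given top, so $\Pi$ is Borel.

\begin{lemma}\label{lemma:stable}
The problem $\Pi$ has a stable algorithm.
\end{lemma}
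\begin{proof}
Let $\Omega \defeq [0;1]^\N$ with the product Lebesgue measure. The values of an input $\theta$ on $X$ form a table, which we also denote by $\theta$, and its values on $V$ are ignored. For $x \in X$, set $F_n(\theta)(x) \defeq \theta(x)$. For $v \in V$, let $F_n(\theta)(v)$ be the set of pyramids with top $v$ and at most $n$ pieces that appear in $\theta$. This is an operator of radius $n$.

Fix $v \in V$. By Corollary~\ref{corl:finite}, almost surely, for all large $n$ and all $u \in N[v]$, the set $F_n(\theta)(u)$ consists of all the appearing pyramids with top $u$. Then $(\ast)$ holds at $v$. Indeed, if $P$ is as in $(\ast)$, every piece other than $a$ lies in $P_{\leq b}$ for some $b$ covered by $a$, and the label of such a $b$ is in $N[v]$. So all the pieces of $P$ satisfy \eqref{eq:appear}, and $P$ appears in $\theta$. This proves \ref{S1}.

Resampling the input at a point of $V$ changes nothing. Let $\theta^\ast$ be obtained by resampling it at $x \in X$. A pyramid that appears in exactly one of $\theta$, $\theta^\ast$ must have a piece labeled by one of the finitely many $v$ with $x \in \dom(v)$. By Corollary~\ref{corl:finite}, applied to both tables, there are almost surely finitely many such pyramids. For every $n$, the maps $F_n(\theta)$ and $F_n(\theta^\ast)$ can differ only at $x$ and at the tops of these pyramids. This proves \ref{S2}.
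\end{proof}

\subsection{Completing the proof of Theorem~\ref{theo:main}}

By Theorem~\ref{theo:transfer} and Lemma~\ref{lemma:stable}, there is a Borel map $h$ with no errors on a conull Borel set that is a union of components of $W$. We restrict attention to that set. Define a Borel table by $\theta(x,i) \defeq h(x)(i)$. By $(\ast)$ and induction on the number of pieces, every pyramid with top $v$ that appears in $\theta$ belongs to $h(v)$. In particular, there are finitely many of them for each $v$.

Now run the Moser--Tardos algorithm with the table $\theta$. Fix a Borel proper coloring $c \colon V \to \N$ of the dependency graph, and a sequence $(\ell_i)_{i \in \N}$ that takes every value in $\N$ infinitely often. Start with $t_0(x) \defeq 0$. At step $i$, put $f_i(x) \defeq \theta(x,t_i(x))$, and \emph{resample} every $v$ such that $c(v) = \ell_i$ and $f_i$ violates $B_v$. This means that $t_{i+1}(x) \defeq t_i(x) + 1$ if $x$ is in the domain of a resampled event, and $t_{i+1}(x) \defeq t_i(x)$ otherwise. All these maps are Borel.

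Consider a resampling of $v$. Collect the resamplings from which it can be reached by a chain in which the times increase and consecutive domains intersect, including the given one. There are finitely many of them, and listing them by time gives a pyramid with top $v$. For a piece $a$ of this pyramid, $\tau_a(x)$ is the number of earlier resamplings involving $x$. Therefore the pyramid appears in $\theta$. Different resamplings of $v$ give pyramids with different numbers of pieces labeled $v$.

It follows that each event is resampled finitely often. Hence each sequence $f_i(x)$ is eventually constant, with a Borel limit $f(x)$. If $f$ violated $B_v$, then $v$ would be resampled at every sufficiently late step $i$ with $\ell_i = c(v)$, which is impossible. Extending $f$ by $0$ to the discarded null set gives a $\mu$-measurable solution. \qed

\begin{remk}\label{remk:everywhere}
By Corollary~\ref{corl:finite}, the same algorithm with a random table solves $\B$ on any single component. Choosing a solution on each component of the discarded null set, we obtain a $\mu$-measurable function that violates no bad event at all.
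\end{remk}

\begin{proof}[Proof of Theorem~\ref{theo:hyper}]
Color $x$ according to whether $f(x) \leq 1/2$, and let the bad event of an edge $S$ be that $S$ is monochromatic, so $p_S = 2^{1-|S|}$. In case (i), $p_S \leq 1/(ed) < p^\ast(d)$. In case (ii), \eqref{eq:GLLL} holds with $\omega(S) \defeq 2p_S \leq 1/2$, since $\prod_{S' \in N(S)} (1 - \omega(S')) \geq 1 - \sum_{S' \in N(S)} \omega(S') \geq 1/2$. Apply Lemma~\ref{lemma:criteria}, Theorem~\ref{theo:main}, and Remark~\ref{remk:everywhere}.
\end{proof}

\begin{remk}\label{remk:frameworks}
In \cite{Ber19}, an instance is an unindexed set of bad events, and it is called Borel when the union of its members is Borel. The family of domains is then only analytic. Correct locally finite instances of that kind reduce to ours as follows. By the first reflection theorem \cite[Theorem 35.10]{Kec}, the family of domains lies in a Borel family $V$ of nonempty finite sets that covers each point finitely often. For $S \in V$, let $B_S$ be the union of the events $B$ with domain $S$, and let $\omega(S) \defeq 1 - \prod_B (1 - \omega(B))$. The new instance is correct because $\sum_B \omega(B)\prod_{B' \neq B}(1-\omega(B')) \leq \omega(S)$.

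Theorem 5.1 of \cite{Ber19} is stated for hereditarily locally finite instances over the space $\mathbf{HF}(X)$ of hereditarily finite sets, and reflection preserves this property too. Choose Borel partial maps $\psi_i$ from $X$ to $\mathbf{HF}(X)$ listing the variables that occur in the shadow over each point. Applying Theorem~\ref{theo:main} with a measure that dominates all the measures $(\psi_i)_\ast\mu$ gives that theorem with $\epsilon = 0$.
\end{remk}

\section{Sharpness in the symmetric case}\label{sec:sharp}

The implication (ii)$\,\Rightarrow\,$(i) of Theorem~\ref{theo:sym} follows from Lemma~\ref{lemma:criteria} and Theorem~\ref{theo:main}. The converse follows from two examples. The first is the tree example behind Shearer's bound, written in terms of variables.

\begin{prop}
If $d \geq 2$ and $p^\ast(d) < p < 1$, then there is a finite $(p,d)$-instance with no solution.
\end{prop}
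\begin{proof}
Let $a_0 \defeq p$, and let $a_{k+1} \defeq p(1-a_k)^{-(d-1)}$ as long as $a_k < 1$. The maximum of $a(1-a)^{d-1}$ on $[0;1]$ is $p^\ast(d)$, so $a_{k+1} \geq a_k \cdot p/p^\ast(d)$. Hence $a_n \geq 1$ for some $n$.

Take the complete rooted $(d-1)$-ary tree of height $n$, with leaves at height $0$, and use its vertices as variables. For a vertex $v$ at height $k$, let $B_v$ be the event that $f(v) \leq a_k$ and $f(u) > a_{k-1}$ for all children $u$ of $v$. Then $p_v \leq p$, and the dependency graph is the tree itself. By induction on $k$, a solution satisfies $f(v) > a_k$ at height $k$. This is impossible at the root.
\end{proof}

\begin{prop}
There is a Borel $(1/4,2)$-instance over a standard probability space $(X,\mu)$ that has $Z_\Lambda > 0$ for all finite $\Lambda$ but has no $\mu$-measurable solution.
\end{prop}
\begin{proof}
We use sinkless orientation on lines. Fix an irrational $\alpha$, and let $V$ be the circle $\R/\Z$ with the countable set $\frac12(\Z + \alpha\Z)/\Z$ removed. Consider the measure-preserving involutions $s(y) \defeq -y$ and $t(y) \defeq \alpha - y$ of $V$. Joining $y$ to $s(y)$ and to $t(y)$ gives a Borel graph whose components are bi-infinite paths.

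Let $X$ be the edge set of this graph, and let $\mu$ be the image of Lebesgue measure under $y \mapsto \set{y,s(y)}$. Using a Borel linear order on $V$, let each variable choose one of the two orientations of its edge with equal probabilities. Let $B_y$ be the event that $y$ is a sink. This is a $(1/4,2)$-instance. By \eqref{eq:Z}, $Z_\Lambda = (m+2)2^{-m-1}$ for a path $\Lambda$ with $m$ vertices, so $Z_\Lambda > 0$ for all finite $\Lambda$.

A $\mu$-measurable solution gives a Borel orientation in which almost no vertex is a sink. Let $A_s$ be the set of $y$ such that the edge $\set{y,s(y)}$ points away from $y$, and define $A_t$ similarly. Then $s(A_s) = V \setminus A_s$ and $t(A_t) = V \setminus A_t$, so both sets have measure $1/2$. Their union is conull, so they are complementary up to a null set. Hence $t(s(A_s)) = A_s$ up to a null set. This contradicts the ergodicity of the irrational rotation $t \circ s$.
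\end{proof}

\section{The LLL and Baire category}\label{sec:Baire}

\subsection{Two facts about admissible weights}

The proof of Theorem~\ref{theo:Baire}(i) assigns values to the variables in sparse batches, while keeping the conditional probabilities of the bad events admissible. The first lemma shows that admissibility can be checked locally at an arbitrarily small cost.

\begin{lemma}\label{lemma:size}
For all $d \in \N$ and $\kappa > 1$ there is $R \in \N$ with the following property. Let $\mathbf p$ be nonnegative weights on a graph with vertex set $V$ and maximum degree at most $d$. If $\kappa^2\mathbf p$ is admissible on every ball of radius $R$, then $\mathbf p$ is admissible on $V$.
\end{lemma}
\begin{proof}
Choose $R \geq 1$ with $(1 - 1/\kappa)^{-d/R} \leq \kappa$. For finite $\Lambda$ and $v \in \Lambda$, in the notation of \eqref{eq:rec}, define
\[
\varrho_0(v,\Lambda) \defeq 0 \qquad\text{and}\qquad \varrho_{k+1}(v,\Lambda) \defeq \kappa p_v \prod_{i} \big(1 - \varrho_k(u_i,\Lambda_i)\big)^{-1}.
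\]
Induction on $k \leq R$ proves the following three statements together. The number $\varrho_k(v,\Lambda)$ depends on $\Lambda$ only through $\Lambda \cap N_k[v]$. By \eqref{eq:rec}, $\kappa\varrho_k(v,\Lambda) \leq \varrho_{\kappa^2\mathbf p}(v,\Lambda) < 1$ whenever $\kappa^2\mathbf p$ is admissible on $\Lambda$. And hence $\varrho_k(v,\Lambda) < 1/\kappa$ for all $v$ and $\Lambda$. In particular, $\varrho_{R+1}$ is defined, and
\[
\varrho_{R+1}(v,\Lambda) \leq \kappa p_v(1-1/\kappa)^{-d} \leq \kappa^R \varrho_1(v,\Lambda).
\]

Let $\bar\varrho \defeq (\varrho_1\cdots\varrho_R)^{1/R} < 1$. The function $y \mapsto -\log(1-e^y)$ is convex on $(-\infty;0)$, so $\prod_{k=1}^R (1-\varrho_k)^{-1/R} \geq (1 - \bar\varrho)^{-1}$. This is also true at vertices of weight zero, where every $\varrho_k$ vanishes. Therefore
\[
\kappa\,\bar\varrho(v,\Lambda) \geq \prod_{k=1}^R \varrho_{k+1}(v,\Lambda)^{1/R} \geq \kappa p_v \prod_i \big(1 - \bar\varrho(u_i,\Lambda_i)\big)^{-1}.
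\]
Comparing with \eqref{eq:rec} and using induction on $|\Lambda|$, we get $\varrho_{\mathbf p}(v,\Lambda) \leq \bar\varrho(v,\Lambda) < 1$ and $Z_\Lambda(\mathbf p) > 0$.
\end{proof}

The second lemma uses the fact that $Z_\Lambda$ is an affine function of the weights on a clique. This idea underlies a rounding algorithm of Harvey, Srivastava, and Vondr\'ak \cite{HSV}.

\begin{lemma}\label{lemma:round}
Let $\mathbf p$ be admissible on a finite set $\Lambda$, and let $K \subseteq \Lambda$ be a clique. Let $\mathbf p^a$, for $a \in [0;1]$, be nonnegative weights that depend measurably on $a$, agree with $\mathbf p$ outside $K$, and have average $\mathbf p$. Then $\mathbf p^a$ is admissible on $\Lambda$ for a set of $a$ of positive measure.
\end{lemma}
\begin{proof}
For $\Lambda' \subseteq \Lambda$, an independent set contains at most one vertex of $K$. So Lemma~\ref{lemma:inversion}, which is a statement about weights only, gives
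\[
\frac{Z_{\Lambda'}(\mathbf p^a)}{Z_{\Lambda' \setminus K}(\mathbf p)} = 1 - \sum_{v \in K \cap \Lambda'} p^a_v\, \sigma_{\Lambda' \setminus K}(N[v]),
\]
where $\sigma$ is computed from $\mathbf p$. The right-hand side is smallest when $\Lambda' = \Lambda$. Its average over $a$ is then $Z_\Lambda(\mathbf p)/Z_{\Lambda\setminus K}(\mathbf p) > 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:Baire}(i)}

Choose $\kappa_0 > \kappa_1 > \cdots > 1$ with $\kappa_0 p < p^\ast(d)$. Let $R_n$ be given by Lemma~\ref{lemma:size} for $\kappa = \sqrt{\kappa_n/\kappa_{n+1}}$. Consider the locally finite Borel graph on $X$ in which two variables are adjacent if they lie in a common domain.

We use the following result of Marks and Unger \cite[Lemma 3.1]{MU}. Given a locally finite Borel graph on a Polish space and integers $r_n$, there are $r_n$-separated Borel sets $A_n$ whose union is comeager and is a union of components. Apply it with $r_n = 2R_n + 1$, and make the sets $A_n$ disjoint.

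We define $f$ on $A_0$, $A_1$, \ldots{} in turn. Let $\mathbf p_n$ consist of the probabilities of the bad events when the variables in $A_0 \cup \cdots \cup A_{n-1}$ take their assigned values and the others are independent and uniform. We maintain that $\kappa_n\mathbf p_n$ is admissible on $V$. For $n = 0$ this holds by Lemma~\ref{lemma:criteria}.

For $x \in A_n$, let $K_x \defeq \set{v : x \in \dom(v)}$, and let $\Lambda_x$ be the finite set of events within distance $2R_n$ of the clique $K_x$. Consider the values $a$ such that $\kappa_n\mathbf p_n$ stays admissible on $\Lambda_x$ after setting $f(x) = a$ alone. By Fubini's theorem and Lemma~\ref{lemma:round}, they form a set of positive measure. By large section uniformization \cite[Corollary 18.7]{Kec}, we can choose such a value $f(x)$ as a Borel function of $x$. Make all these assignments at once.

A ball of radius $R_n$ in the dependency graph meets at most one clique $K_x$ with $x \in A_n$, and if it meets $K_x$, then it lies in $\Lambda_x$. So $\kappa_n\mathbf p_{n+1}$ is admissible on every such ball. By Lemma~\ref{lemma:size}, $\kappa_{n+1}\mathbf p_{n+1}$ is admissible on $V$.

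Finally, suppose that $\dom(v) \subseteq \bigcup_n A_n$. For large $n$, the weight of $v$ in $\mathbf p_n$ is $1$ if $f$ violates $B_v$ and $0$ otherwise. Admissibility on $\set{v}$ rules out the value $1$. It remains to set $f \defeq 0$ outside $\bigcup_n A_n$. \qed

\subsection{Proof of Theorem~\ref{theo:Baire}(ii)}

We start from a hypergraph on $2^\N$ that has no Baire-measurable proper $2$-coloring, in the spirit of the graph $G_0$ of \cite{KST}. It is not locally finite, so we pass the color of each vertex to its edges along chains of auxiliary variables.

Let $b_1 \defeq 1/10$ and $b_{n+1} \defeq b_n^2/4$. Choose $k_n = 2^{m_n}$ so large that $(1-b_{n+1})^{3k_n} \leq b_{n+1}$. For $n \geq 1$, an \emph{$n$-block} is a class of the relation on $2^\N$ of agreeing outside the coordinates $n$, \ldots, $n+m_n-1$. Each $n$-block has $k_n$ elements.

Let $X \defeq 2^\N \sqcup (2^\N \times \set{0,1} \times \set{1,2,\ldots})$, with the sum topology. A variable $x \in 2^\N$ receives a uniformly random color in $\set{0,1}$. A variable $(x,i,n)$ is \emph{off} with probability $b_n$ and \emph{on} otherwise. For $x \in 2^\N$, $i \in \set{0,1}$, $n \geq 1$, and an $n$-block $Q$, the bad events are:
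\begin{itemize}
\item[--] $C_0(x,i)$: $x$ has color $i$ and $(x,i,1)$ is off;
\item[--] $C_n(x,i)$: $(x,i,n)$ is on and $(x,i,n+1)$ is off;
\item[--] $E_n(Q,i)$: $(x,i,n)$ is on for all $x \in Q$.
\end{itemize}
This instance is Borel, and each variable lies in at most three domains.

To check that it is correct, omit the arguments from the notation and set $\omega(C_{n-1}) \defeq b_n(1 - b_n)$ and $\omega(E_n) \defeq b_{n+1}$. We have $1 - b_n \leq (1-b_n^2)(1 - b_n + b_n^2)$ and $1 - b_n^2 = 1 - 4b_{n+1} \leq (1-b_{n+1})^4$, so
\begin{equation}\label{eq:b}
1 - b_n \leq (1-b_{n+1})^4\,\big(1 - \omega(C_{n-1})\big).
\end{equation}
We verify \eqref{eq:GLLL} for each type of event.
\begin{itemize}
\item[--] The event $C_0$ has probability $b_1/2 \leq b_1(1-b_1)^4$, and it has three neighbors, each with $\omega \leq b_1$.
\item[--] For $n \geq 1$, the event $C_n$ has probability $(1-b_n)b_{n+1}$. Its neighbors are $C_{n-1}$, $C_{n+1}$, $E_n$, and $E_{n+1}$, and the last three have $\omega \leq b_{n+1}$. So \eqref{eq:GLLL} follows from \eqref{eq:b}.
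\item[--] The event $E_n$ has $k_n$ neighbors of type $C_{n-1}$ and $k_n$ of type $C_n$. By \eqref{eq:b} and the choice of $k_n$, its probability is $(1-b_n)^{k_n} \leq b_{n+1}\big((1-\omega(C_{n-1}))(1-\omega(C_n))\big)^{k_n}$.
\end{itemize}

Now suppose that $f$ is Baire-measurable and $\Def(f)$ is meager. Call $x \in 2^\N$ \emph{good} if neither $x$ nor any variable $(x,i,n)$ lies in $\Def(f)$. The good points form a comeager set. There are a color $i$ and a cylinder $U \subseteq 2^\N$, given by the first $n \geq 1$ coordinates, such that the good points of color $i$ are comeager in $U$. The $n$-blocks in $U$ are the orbits of a finite group of homeomorphisms of $U$, so some $n$-block $Q$ consists of good points of color $i$.

For $x \in Q$, the events $C_0(x,i)$, \ldots, $C_{n-1}(x,i)$ are not violated, so $(x,i,n)$ is on. Then $E_n(Q,i)$ is violated, which contradicts the goodness of the points of $Q$. \qed

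\end{document}
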